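\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\def\Ric{\operatorname{Ric}}
\def\Vol{\operatorname{Vol}}
\def\Area{\operatorname{Area}}
\def\dv{\operatorname{div}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[A sharp isoperimetric theorem]{A sharp isoperimetric theorem for K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact K\"ahler manifold with $\Ric\ge K>0$, a region which occupies a fraction $v$ of the volume has perimeter at least $2\sqrt K\,v(1-v)$ times the total volume. In particular the Cheeger constant is at least $\sqrt K$. This bound is sharp in every dimension, and it is attained exactly when the manifold splits off a round $\mathbb P^1$ of curvature $K$. It is the optimal K\"ahler form of the L\'evy--Gromov inequality at half volume. The proof connects the isoperimetric inequality to the eigenvalue estimate of Lichnerowicz by an infinite chain of sharp functional inequalities.
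\end{abstract}
\maketitle

\section{Introduction}

The model space for the comparison theorems of Bishop, Myers, Lichnerowicz and L\'evy--Gromov is the round sphere, which is K\"ahler only in real dimension two. It is therefore natural to ask for the optimal form of these theorems on K\"ahler manifolds. One line of work strengthens the curvature hypothesis. Li and Wang \cite{LW} compared with complex space forms under a lower bound on the bisectional curvature. Ni and Zheng \cite{NZ} obtained such comparisons from lower bounds on the orthogonal Ricci curvature and the holomorphic sectional curvature, and they drew attention to the gap between the Riemannian and the K\"ahler comparison theories. Datar and Seshadri \cite{DS} recently proved the sharp volume bound under positive holomorphic sectional curvature.

A second line of work keeps the Ricci lower bound as the only hypothesis. Its oldest result is the estimate of Lichnerowicz \cite{Lich}: if $\Ric\ge K>0$, the first eigenvalue of a compact K\"ahler manifold satisfies $\lambda_1\ge 2K$, in every dimension. Munteanu \cite{Mun} found the sharp bound for the bottom of the spectrum under a negative lower bound. Liu \cite{Liu} and Baudoin--Munteanu \cite{BM} improved several Riemannian estimates, among them the Sobolev inequalities. Fujita \cite{Fuj}, for Einstein metrics, and K.~Zhang \cite{Zh}, in general, showed that $\mathbb P^m$ has the largest volume, and Li, Miao and Zhang \cite{LMZ} determined the sharp volume gap. To our knowledge no sharp K\"ahler counterpart of the L\'evy--Gromov isoperimetric inequality \cite{Gr} has been found in complex dimension at least two. The goal of this paper is to prove one.

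We first fix the notation. Let $(M^m,g)$ be a compact connected K\"ahler manifold of complex dimension $m$, with complex structure $J$. The Ricci tensor and the Laplacian $\Delta$ are the Riemannian ones. Let $\mu$ be the volume measure, normalized to have total mass one. For a set $E$ of finite perimeter let $P(E)$ be its perimeter divided by $\Vol(M)$, so that $P(E)=\Area(\partial E)/\Vol(M)$ when $\partial E$ is smooth. The isoperimetric profile and the Cheeger constant are
$$
I_M(v)=\inf_{\mu(E)=v}P(E),\qquad h(M)=\inf_{0<v\le 1/2}\frac{I_M(v)}{v}.
$$
We write $\mathbb P^1_K$ for the round sphere of Gauss curvature $K$. We say that $M$ {\it splits off} $\mathbb P^1_K$ if it is holomorphically isometric to $\mathbb P^1_K\times N$ for some K\"ahler manifold $N$, which may be a point.

\begin{theorem}\label{thm-main}
Let $(M^m,g)$ be a compact K\"ahler manifold with $\Ric\ge Kg$, $K>0$. Then every set $E\subset M$ of finite perimeter satisfies
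\begin{equation}\label{eq-main}
P(E)\ \ge\ 2\sqrt K\,\mu(E)\big(1-\mu(E)\big).
\end{equation}
Equality holds for some $E$ with $0<\mu(E)<1$ if and only if $M$ splits off $\mathbb P^1_K$. Any such $E$ has $\mu(E)=\frac12$.
\end{theorem}

Thus a hypersurface which bisects the volume has area at least $\frac{\sqrt K}{2}\Vol(M)$. The bound is attained in every dimension, by the product of an equator of $\mathbb P^1_K$ with any $N^{m-1}$ satisfying $\Ric\ge K$. The theorem gives the optimal value of three classical constants.

\begin{corollary}\label{cor-cheeger}
Let $M$ be as in Theorem \ref{thm-main}.

(i) $h(M)\ge\sqrt K$, with equality if and only if $M$ splits off $\mathbb P^1_K$.

(ii) Every Lipschitz function $f$, with mean value $\bar f$, satisfies
$$\sqrt K\int_M|f-\bar f|\,d\mu\le\int_M|\nabla f|\,d\mu .$$

(iii) $I_M(v)\ge\frac{\sqrt K}{2}\,(2v)^{1-\frac1{2m}}$ for $0\le v\le\frac12$.

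\noindent The constants in (ii) and (iii) are optimal for every $m$.
\end{corollary}

\begin{remark}
The L\'evy--Gromov inequality gives $h(M)\ge c_m\sqrt K$ with $c_2=\sqrt3/2$ and $c_m\to\sqrt{2/\pi}\approx0.798$ as $m\to\infty$. One can do better by inserting $\lambda_1\ge2K$ into the Buser inequality of De Ponti and Mondino \cite{DM}. This gives
$$h(M)\ge\sqrt{\frac{\pi K}{2}}\,\sup_{0<\phi<\pi/2}\frac{\sin^2\phi}{\phi}\approx0.908\sqrt K.$$
Part (ii) is the $L^1$ counterpart of the Lichnerowicz estimate. Both have a sharp constant which does not depend on the dimension.
\end{remark}

The same bound holds for minimal hypersurfaces, whatever volume they enclose.

\begin{corollary}\label{cor-min}
Let $M$ be as in Theorem \ref{thm-main}. Every closed embedded minimal real hypersurface $\Sigma\subset M$ satisfies $\Area(\Sigma)\ge\frac{\sqrt K}{2}\Vol(M)$. If equality holds, then $M$ splits off $\mathbb P^1_K$.
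\end{corollary}

Theorem \ref{thm-main} is the limit of a sequence of functional inequalities. For an integer $k\ge0$ put
$$
Z_k=\int_0^1(1-t^2)^k\,dt,\qquad \chi_k(x)=\frac1{Z_k}\int_0^x(1-t^2)^k\,dt\quad(|x|\le1).
$$

\begin{theorem}\label{thm-chain}
Let $(M^m,g)$ be a compact K\"ahler manifold with $\Ric\ge g$. For every integer $k\ge0$ and every Lipschitz function $\theta:M\to[-1,1]$,
$$
\frac1{2Z_k}\int_M\Big((1-\theta^2)^k|\nabla\theta|^2+\frac{k+2}{k+1}(1-\theta^2)^{k+1}\Big)d\mu+\Big(\int_M\chi_k(\theta)\,d\mu\Big)^2\ \ge\ 1 .
$$
For every $k$, equality holds when $\theta$ is the height function on $\mathbb P^1_1\times N$.
\end{theorem}

The case $k=0$ is the Lichnerowicz estimate. As $k\to\infty$ the weight $(1-\theta^2)^k$ concentrates on the level set $\{\theta=0\}$, and the inequality turns into (\ref{eq-main}). The proof is an induction on $k$. We take a minimizer of the $k$-th functional and show, by a Bochner formula, that the $(k-1)$-th functional is no larger on the same function. The K\"ahler condition allows us to give different weights to the $(2,0)$-part and the $(1,1)$-part of the Hessian. At the $k$-th step the correct ratio of the weights is $k/(k+2)$.

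Several of the ingredients have a history. The two parts of the Hessian were treated separately in \cite{Mun,Liu,BM}. Integral Bochner identities for solutions of semilinear equations go back to Gidas--Spruck \cite{GS} and Bidaut-V\'eron--V\'eron \cite{BV}. The approximation of the perimeter by double-well energies is due to Modica and Mortola \cite{MM}, and after a change of variable our wells are of the type studied by Alt and Phillips \cite{AP}. Bobkov \cite{Bo} and Bakry--Ledoux \cite{BL} derived Gaussian isoperimetry from functional inequalities. The family in Theorem \ref{thm-chain} and the induction through it appear to be new.

We stress that (\ref{eq-main}) is sharp only at $v=\frac12$, and that we do not determine the best lower bound for $I_M(v)$ at other volumes. In Section 6 we show that, in contrast with the Riemannian case, no single K\"ahler manifold is extremal for all $v$ when $m\ge2$. We also state a conjecture for the whole profile there.

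After scaling the metric we may take $K=1$. We assume $\Ric\ge g$ from now on.

\section{A Bochner type inequality}

For a smooth real function $\theta$ write $\nabla^2\theta=S^++S^-$, where
$$
S^{\pm}(U,V)=\tfrac12\big(\nabla^2\theta(U,V)\pm\nabla^2\theta(JU,JV)\big).
$$
The two parts are orthogonal to each other, and $\operatorname{tr}S^+=\Delta\theta$. We identify symmetric tensors with endomorphisms. The next lemma is standard.

\begin{lemma}\label{lem-div}
On any K\"ahler manifold,
\begin{equation}\label{eq-div}
\dv S^+=\tfrac12\,d\Delta\theta,\qquad \dv S^-=\tfrac12\,d\Delta\theta+\Ric(\nabla\theta,\cdot).
\end{equation}
If $M$ is compact and $\Ric\ge g$, then $\lambda_1\ge2$, and every solution of $\Delta\theta=-2\theta$ has $S^-=0$.
\end{lemma}

\begin{proof}
The two-form $\alpha=S^+(J\cdot,\cdot)$ is a constant multiple of $\sqrt{-1}\partial\bar\partial\theta$, so it is closed. Summing $d\alpha(e_i,Je_i,V)=0$ over a real orthonormal frame gives $-2\dv S^+(V)+V(\Delta\theta)=0$. The second identity then follows from $\dv\nabla^2\theta=d\Delta\theta+\Ric(\nabla\theta,\cdot)$. If $\Delta\theta=-\lambda\theta$, integrating $\dv(S^-\nabla\theta)$ gives
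$$
0=\int_M\Big(|S^-|^2-\frac\lambda2|\nabla\theta|^2+\Ric(\nabla\theta,\nabla\theta)\Big)d\mu .
$$
The last two claims follow.
\end{proof}

For a function $\theta$ with values in $[-1,1]$ we use the notation
\begin{equation}\label{eq-not}
y=1-\theta^2,\qquad Q=|\nabla\theta|^2,\qquad \eps=Q-y,\qquad \delta=\Delta\theta+2\theta,
\end{equation}
and
$$
e_j=y^jQ+\frac{j+2}{j+1}\,y^{j+1}\qquad(j\ge0).
$$
Both $\eps$ and $\delta$ vanish for the height function on $\mathbb P^1_1\times N$. A prime denotes the derivative with respect to $\theta$. We shall often use the identity
\begin{equation}\label{eq-poly}
(\theta y^j)'=(2j+1)y^j-2j\,y^{j-1}.
\end{equation}

\begin{proposition}\label{prop-bochner}
Let $k\ge1$ be an integer and $\sigma\in\mathbb R$. Let $\theta$ be a smooth function on an open set $\Omega\subset M$, with $|\theta|<1$, which solves
\begin{equation}\label{eq-EL}
\delta=\frac{k\theta\eps}{y}+\sigma .
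\end{equation}
Put $\beta=\frac k{k+2}$, $a=k\theta y^{k-1}$, $b=-(2k+1)\theta y^k$, $T=S^++\theta g$, and
\begin{equation}\label{eq-X}
X=y^k\Big(S^-\nabla\theta+\beta\,T\nabla\theta-\frac{1+\beta}2\,\delta\,\nabla\theta\Big)+\big(a\eps+b+\sigma y^k\big)\nabla\theta .
\end{equation}
Then on $\Omega$ we have
\begin{equation}\label{eq-first}
\dv(y^k\nabla\theta)=-a\eps+\sigma y^k-2(k+1)\theta y^k
\end{equation}
and
\begin{equation}\label{eq-second}
\begin{split}
\dv X\ \ge\ &(k+1)\big(2k\,e_{k-1}-(2k+1)e_k\big)-2(k+1)\sigma\theta y^k\\
&+k\,y^{k-2}\eps^2+\frac{\sigma^2y^k}{k+2}.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Note that $\nabla(y^k)=-2a\nabla\theta$ and $aQ=k\theta y^k+a\eps$. Equation (\ref{eq-EL}) says that $y^k\delta=a\eps+\sigma y^k$. Since $\dv(y^k\nabla\theta)=-2aQ+y^k(\delta-2\theta)$, we obtain (\ref{eq-first}).

To prove (\ref{eq-second}), fix a point and a unit vector $\nu$ there with $\nabla\theta=\sqrt Q\,\nu$. If $Q=0$, any unit vector will do. Put $A=S^-(\nu,\nu)$ and $B=T(\nu,\nu)$. Evaluating $S^\pm$ on $\nu$ and on $J\nu$, we get
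$$
|S^-|^2\ge2A^2,\qquad |S^+|^2\ge2(B-\theta)^2.
$$
Since $\nabla\eps=2\nabla^2\theta(\nabla\theta)+2\theta\nabla\theta$, we also have
$$
\langle\nabla\eps,\nabla\theta\rangle=2Q(A+B).
$$
By (\ref{eq-div}),
$$
\dv S^-=\tfrac12d\delta+(\Ric-g)(\nabla\theta,\cdot),\qquad \dv T=\tfrac12d\delta .
$$
Moreover $\langle S^-,\nabla^2\theta\rangle=|S^-|^2$ and $\langle T,\nabla^2\theta\rangle=|S^+|^2+\theta\Delta\theta$. Using $\Ric\ge g$ and $\Delta\theta=\delta-2\theta$, we find
\begin{align*}
\dv\big(S^-\nabla\theta-\tfrac12\delta\nabla\theta\big)&\ge2A^2+\theta\delta-\tfrac12\delta^2,\\
\dv\big(T\nabla\theta-\tfrac12\delta\nabla\theta\big)&\ge2B^2-4\theta B+2\theta\delta-\tfrac12\delta^2 .
\end{align*}
Let $X_0=X-\sigma y^k\nabla\theta$. It follows that
\begin{equation}\label{eq-sum}
\begin{split}
\dv X_0\ \ge\ &y^k\big(2A^2+\theta\delta-\tfrac12\delta^2\big)-2aQA+aQ\delta\\
&+\beta\Big(y^k\big(2B^2-4\theta B+2\theta\delta-\tfrac12\delta^2\big)-2aQB+aQ\delta\Big)\\
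&+a'Q\eps+2aQ(A+B)+a\eps(\delta-2\theta)\\
&+b'Q+b(\delta-2\theta).
\end{split}
\end{equation}
We sort the right hand side into four groups.

(1) The terms containing $A$ add up to $2y^kA^2\ge0$.

(2) Since $2(1-\beta)k=4\beta$, the terms containing $B$ add up to
$$
2\beta y^kB^2+\big(2(1-\beta)aQ-4\beta\theta y^k\big)B=2\beta y^kB^2+4\beta\theta y^{k-1}\eps B\ \ge\ -2\beta\theta^2y^{k-2}\eps^2 .
$$

(3) The coefficient of the first power of $\delta$ is
$$(1+2\beta)\theta y^k+(1+\beta)aQ+a\eps+b.$$
Since $1+2\beta+k(1+\beta)=2k+1$, it equals $(2+\beta)a\eps$. So the terms containing $\delta$ add up to
$$
(2+\beta)a\eps\delta-\frac{1+\beta}2y^k\delta^2 .
$$

(4) The remaining terms are
$$
a'Q\eps-2\theta a\eps+b'Q-2\theta b=a'\eps^2+(ay+b)'\eps+(by)'.
$$
Here $ay+b=-(k+1)\theta y^k$ and $by=-(2k+1)\theta y^{k+1}$. By (\ref{eq-poly}) and $\eps=Q-y$,
\begin{align*}
(ay+b)'\eps+(by)'&=(k+1)\big(2k\,y^{k-1}-(2k+1)y^k\big)Q\\
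&\qquad+2(k+1)^2y^k-(2k+1)(k+2)y^{k+1}\\
&=(k+1)\big(2k\,e_{k-1}-(2k+1)e_k\big).
\end{align*}

Thus $\dv X_0\ge(k+1)\big(2k\,e_{k-1}-(2k+1)e_k\big)+\mathcal Q$, where
$$
\mathcal Q=\big(a'-2\beta\theta^2y^{k-2}\big)\eps^2+(2+\beta)a\eps\delta-\frac{1+\beta}2y^k\delta^2 .
$$
We now substitute (\ref{eq-EL}) and $a'=ky^{k-1}-2k(k-1)\theta^2y^{k-2}$. The coefficient of $\theta^2y^{k-2}\eps^2$ in $\mathcal Q$ is
$$
-2k(k-1)-2\beta+(2+\beta)k^2-\frac{1+\beta}2k^2=2k-\frac{2k+k^2}{k+2}=k .
$$
Since $y+\theta^2=1$, this gives
$$
\mathcal Q=k\,y^{k-2}\eps^2+\sigma a\eps-\frac{k+1}{k+2}\,\sigma^2y^k .
$$
Adding $\sigma$ times (\ref{eq-first}) yields (\ref{eq-second}).
\end{proof}

\section{Proof of the functional inequalities}

Integrating (\ref{eq-poly}) gives, for $k\ge1$,
\begin{equation}\label{eq-Z}
(2k+1)Z_k=2kZ_{k-1},\qquad \chi_k(x)-\chi_{k-1}(x)=\frac{x(1-x^2)^k}{(2k+1)Z_k}.
\end{equation}
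The first identity shows that $(2k+1)Z_k$ increases with $k$. Hence
\begin{equation}\label{eq-Z2}
(2k+1)Z_k\ge3Z_1=2\qquad(k\ge1).
\end{equation}

In order to treat the equality case, we work with a slightly more general functional than the one in Theorem \ref{thm-chain}. Fix $t_0\in(-1,1)$ and $\eta\in[0,\frac12]$, and put
$$
G(t)=t^2+\eta(t-t_0)^2 .
$$
Let $\psi_k(x)=\int_0^x(1-t^2)^{k/2}dt$. Let $\mathcal A_k$ be the set of functions $\theta:M\to[-1,1]$ with $\psi_k(\theta)\in W^{1,2}(M)$. It contains all Lipschitz functions with values in $[-1,1]$. For $\theta\in\mathcal A_k$ define
\begin{align*}
\mathcal E_k(\theta)&=\frac1{2Z_k}\int_M\Big(|\nabla\psi_k(\theta)|^2+\frac{k+2}{k+1}\,y^{k+1}\Big)d\mu,\\
\mathcal M_k(\theta)&=\int_M\chi_k(\theta)\,d\mu,\qquad \mathcal F_k(\theta)=\mathcal E_k(\theta)+G\big(\mathcal M_k(\theta)\big),
\end{align*}
and let $f_k=\inf_{\mathcal A_k}\mathcal F_k$. For $k=0$, with $\bar\theta=\mathcal M_0(\theta)$ the mean value of $\theta$, we have
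\begin{equation}\label{eq-F0}
\mathcal F_0(\theta)=1+\frac12\int_M\big(|\nabla\theta|^2-2(\theta-\bar\theta)^2\big)d\mu+\eta(\bar\theta-t_0)^2 .
\end{equation}
So $f_0\ge1$ by Lemma \ref{lem-div}.

\begin{proposition}\label{prop-step}
Let $k\ge1$ and $N_k=2(k+1)(2k+1)Z_k$. The infimum $f_k$ is attained by a continuous function $\theta$, which is smooth on $\Omega=\{|\theta|<1\}$ and belongs to $\mathcal A_{k-1}$. Put
$$
\sigma=G'\big(\mathcal M_k(\theta)\big),\qquad D=\mathcal M_{k-1}(\theta)-\mathcal M_k(\theta),
$$
$$
R=\int_\Omega\Big(k\,y^{k-2}\eps^2+\frac{\sigma^2y^k}{k+2}\Big)d\mu .
$$
Then
\begin{equation}\label{eq-step}
(N_kD)^2\le2(k+1)R,\qquad \mathcal F_{k-1}(\theta)+\frac R{4N_k}\le\mathcal F_k(\theta).
\end{equation}
In particular $1\le f_0\le f_1\le f_2\le\cdots$.
\end{proposition}

\begin{proof}
{\it Step 1: the minimizer.} Let $\ell=\psi_k(1)$. Let $\vartheta:\mathbb R\to[-1,1]$ be the inverse of $\psi_k$ on $[-\ell,\ell]$, extended by the constants $\pm1$. Since
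\begin{equation}\label{eq-comp}
\ell-|\psi_k(x)|\ \text{ is comparable to }\ (1-x^2)^{\frac k2+1}\ \text{ on }[-1,1],
\end{equation}
the function $\vartheta$ is H\"older continuous. The functions
$$W=\frac{k+2}{k+1}(1-\vartheta^2)^{k+1}\qquad\text{and}\qquad\chi_k\circ\vartheta$$
are $C^1$ on $\mathbb R$. Their derivatives, $-2(k+2)\vartheta(1-\vartheta^2)^{k/2}$ and $Z_k^{-1}(1-\vartheta^2)^{k/2}$, are bounded and H\"older continuous. Consider on $W^{1,2}(M)$ the functional
$$
u\longmapsto\frac1{2Z_k}\int_M\big(|\nabla u|^2+W(u)\big)d\mu+G\Big(\int_M\chi_k(\vartheta(u))\,d\mu\Big).
$$
Truncating $u$ at $\pm\ell$ does not increase it, and for $|u|\le\ell$ it equals $\mathcal F_k(\vartheta(u))$. By the direct method it has a minimizer $u$ with $|u|\le\ell$. Then $\theta=\vartheta(u)$ attains $f_k$. Since $u$ minimizes over all of $W^{1,2}(M)$, it satisfies
$$
\Delta u=y^{k/2}\big(\sigma-(k+2)\theta\big)\qquad\text{on }M.
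$$
The right hand side is a bounded H\"older function of $u$. Elliptic regularity gives $u\in C^2(M)$, and $u$ is smooth on $\Omega$. On $\Omega$ we have
\begin{equation}\label{eq-utheta}
\nabla u=y^{k/2}\nabla\theta,\qquad \nabla^2u=y^{k/2}\Big(\nabla^2\theta-\frac{k\theta}y\,d\theta\otimes d\theta\Big).
\end{equation}
So $\Delta\theta=k\theta Q/y-(k+2)\theta+\sigma$, which is equation (\ref{eq-EL}).

{\it Step 2: bounds near $\partial\Omega$.} Below, $C$ denotes constants which may depend on $u$ and $k$. The functions $\ell\pm u$ are nonnegative and $C^2$ on a closed manifold. Taylor's formula along geodesics therefore gives
\begin{equation}\label{eq-gl}
|\nabla u|^2\le Cw,\qquad w:=\ell-|u| .
\end{equation}
By (\ref{eq-comp}) and (\ref{eq-utheta}) this implies, on $\Omega$,
\begin{equation}\label{eq-bounds}
y^{\frac k2-1}Q\le C,\qquad y^{\frac k2-1}|\eps|\le C,\qquad y^{\frac k2}|\nabla^2\theta|\le C,\qquad y^{\frac k2}|\delta|\le C .
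\end{equation}
There are two consequences.

First, $|\nabla\psi_{k-1}(\theta)|^2=y^{k-1}Q$ is bounded on $\Omega$. The function $\psi_{k-1}(\theta)$ is the uniform limit of its truncations at levels increasing to $\pm\psi_{k-1}(1)$. These truncations are uniformly Lipschitz on $M$, so $\psi_{k-1}(\theta)$ is Lipschitz, and its gradient vanishes almost everywhere off $\Omega$. Thus $\theta\in\mathcal A_{k-1}$, and
$$\mathcal E_j(\theta)=\frac1{2Z_j}\int_\Omega e_j\,d\mu\qquad\text{for }j=k-1,\,k.$$

Second, if $Y$ denotes either $y^k\nabla\theta$ or the vector field $X$ in (\ref{eq-X}), then $|Y|\le C|\nabla u|$ on $\Omega$. For small $r>0$ let $\zeta_r=\min\{1,(w/r-1)_+\}$. This is a Lipschitz function with compact support in $\Omega$, and it increases to $1$ on $\Omega$ as $r$ decreases to $0$. By (\ref{eq-gl}),
\begin{equation}\label{eq-cut}
\Big|\int_\Omega\zeta_r\dv Y\,d\mu\Big|\le\frac Cr\int_{\{r<w<2r\}}|\nabla u|^2d\mu\le C\mu\{0<w<2r\}\longrightarrow0 .
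\end{equation}

{\it Step 3: the comparison.} By (\ref{eq-Z}),
$$
N_kD=-2(k+1)\int_\Omega\theta y^k\,d\mu
$$
and
$$
N_k\big(\mathcal E_{k-1}(\theta)-\mathcal E_k(\theta)\big)=(k+1)\int_\Omega\big(2k\,e_{k-1}-(2k+1)e_k\big)d\mu .
$$
Multiply (\ref{eq-first}) and (\ref{eq-second}) by $\zeta_r$, integrate, and let $r\to0$. By (\ref{eq-bounds}), all terms on the right hand sides are bounded, except possibly $k\,y^{k-2}\eps^2$, which is nonnegative. So (\ref{eq-cut}), dominated convergence and monotone convergence give
\begin{equation}\label{eq-int1}
N_kD=\int_\Omega\big(k\theta y^{k-1}\eps-\sigma y^k\big)d\mu
\end{equation}
and
\begin{equation}\label{eq-int2}
N_k\big(\mathcal E_{k-1}(\theta)-\mathcal E_k(\theta)+\sigma D\big)+R\le0 .
\end{equation}
In particular $R$ is finite. The Cauchy--Schwarz inequality applied to (\ref{eq-int1}) gives
$$
(N_kD)^2\le R\int_\Omega\big(k\theta^2+k+2\big)y^k\,d\mu\le2(k+1)R .
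$$
This is the first part of (\ref{eq-step}). Together with (\ref{eq-Z2}) it implies $N_kD^2\le R/2$. Finally,
$$G(\mathcal M_{k-1}(\theta))-G(\mathcal M_k(\theta))=\sigma D+(1+\eta)D^2,$$
and $1+\eta\le\frac32$. So (\ref{eq-int2}) yields
$$
N_k\big(\mathcal F_{k-1}(\theta)-\mathcal F_k(\theta)\big)\le-R+\frac32N_kD^2\le-\frac R4 .
$$
This is the second part of (\ref{eq-step}), and it gives $f_{k-1}\le f_k$.
\end{proof}

The inequality in Theorem \ref{thm-chain} is the statement $f_k\ge1$ for $\eta=0$. The height function on $\mathbb P^1_1\times N$ is uniformly distributed on $[-1,1]$ and satisfies $Q=y$. For this function $\mathcal M_k=0$, and (\ref{eq-Z}) gives
$$\mathcal E_k=\frac{2k+3}{k+1}\cdot\frac{Z_{k+1}}{2Z_k}=1.$$
This completes the proof of Theorem \ref{thm-chain}.

The equality case of Theorem \ref{thm-main} is already detected at the first step of the chain.

\begin{proposition}\label{prop-rigid}
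Let $\eta=\frac12$. If $f_1=1$, then $t_0=0$ and $M$ splits off $\mathbb P^1_1$.
\end{proposition}

\begin{proof}
Let $\theta$ be the minimizer from Proposition \ref{prop-step} with $k=1$. The set $\Omega$ is not empty. Otherwise $\theta\equiv1$ or $\theta\equiv-1$, and then $\mathcal F_1(\theta)=G(\pm1)>1$.

Since $\mathcal F_0(\theta)\ge1$, (\ref{eq-step}) forces $R=0$, $D=0$ and $\mathcal F_0(\theta)=1$. From $R=0$ we get $\sigma=0$, and $\eps=0$ on $\Omega$. From (\ref{eq-F0}) we get $\bar\theta=t_0$ and $\Delta\theta=-2(\theta-\bar\theta)$. In particular $\theta$ is smooth on $M$. Since $D=0$, we have $\mathcal M_1(\theta)=t_0$, and so $0=\sigma=G'(t_0)=2t_0$. Therefore
$$
\Delta\theta=-2\theta,\qquad|\nabla\theta|^2=1-\theta^2\qquad\text{on }M.
$$
The second equation holds off $\Omega$ because $\theta$ has an extremum at each such point. The first equation shows that $M\setminus\Omega$ has no interior.

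By Lemma \ref{lem-div}, $S^-=0$. Hence $S^+\nabla\theta=\frac12\nabla Q=-\theta\nabla\theta$. Taking the divergence and using (\ref{eq-div}), we get $|S^+|^2-Q=2\theta^2-Q$, that is, $|S^+|^2=2\theta^2$. On $\Omega$ let $\Pi$ be the orthogonal projection onto the plane spanned by $\nabla\theta$ and $J\nabla\theta$. Since $S^+$ commutes with $J$, it acts as $-\theta$ on this plane, and this accounts for its whole norm. So
$$
\nabla^2\theta=-\theta\,\Pi\qquad\text{on }\Omega .
$$
It follows that all covariant derivatives of $\nabla\theta$ and of $J\nabla\theta$ lie in the plane, so $\Pi$ is parallel on $\Omega$. Near $M\setminus\Omega$ the formula $\Pi=-\theta^{-1}\nabla^2\theta$ extends $\Pi$ smoothly. The extension is parallel because $\Omega$ is dense.

By Kobayashi's theorem \cite{Ko}, a compact K\"ahler manifold with positive Ricci curvature is simply connected. The de Rham theorem then gives a holomorphic isometry $M=\Sigma\times N$, where $\Sigma$ is a compact Riemann surface tangent to the image of $\Pi$. The function $\theta$ is a nonconstant function on $\Sigma$ with $\nabla^2\theta=-\theta g$ there. By Obata's theorem \cite{Ob}, $\Sigma=\mathbb P^1_1$.
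\end{proof}

\section{Proof of the isoperimetric theorem}

It remains to let $k$ tend to infinity.

\begin{lemma}\label{lem-limit}
Let $\rho$ be a $1$-Lipschitz function on $M$, and let $v=\mu\{\rho>0\}$. Suppose that near $0$ the measure $\rho_*\mu$ has a density $q$ with $\limsup_{t\to0}q(t)\le p$. Then $f_1\le2p+G(2v-1)$.
\end{lemma}

\begin{proof}
Let $\theta=\max\{-1,\min\{1,\rho\}\}$. Since $Q\le1$ and $y\le1$,
$$
\mathcal E_k(\theta)\le\frac{2k+3}{k+1}\int_{\mathbb R}\frac{(1-t^2)_+^k}{2Z_k}\,d(\rho_*\mu)(t).
$$
The kernel $(1-t^2)^k_+/(2Z_k)$ has Lebesgue integral one. By (\ref{eq-Z2}) it tends to zero uniformly outside any neighborhood of $0$. Hence $\limsup_k\mathcal E_k(\theta)\le2p$. Also $|\chi_k|\le1$, $\chi_k(x)\to\operatorname{sgn}x$, and $\mu\{\rho=0\}=0$. Hence $\mathcal M_k(\theta)\to2v-1$. By Proposition \ref{prop-step} we have $f_1\le f_k\le\mathcal F_k(\theta)$ for all $k\ge1$, and the lemma follows.
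\end{proof}

Now we prove Theorem \ref{thm-main}. Suppose first that $\partial E$ is smooth. Let $\rho$ be the signed distance to $\partial E$, positive inside $E$. Near $0$ the measure $\rho_*\mu$ has a continuous density, whose value at $0$ is $P(E)$. So Lemma \ref{lem-limit} and Proposition \ref{prop-step} give
\begin{equation}\label{eq-key}
1\le f_1\le2P(E)+G\big(2\mu(E)-1\big).
\end{equation}
Every set of finite perimeter is an $L^1$ limit of smooth domains whose perimeters converge to its perimeter (see \cite{Ri}). Hence (\ref{eq-key}) holds for all sets of finite perimeter.

Let $v=\mu(E)$. We may assume that $0<v<1$. Choose $\eta=\frac12$ and $t_0=2v-1$. Then (\ref{eq-key}) reads
$$
1\le f_1\le2P(E)+(2v-1)^2,
$$
which gives $P(E)\ge2v(1-v)$. If equality holds, then $f_1=1$. By Proposition \ref{prop-rigid}, $v=\frac12$ and $M$ splits off $\mathbb P^1_1$. Conversely, in $\mathbb P^1_1\times N$ the product of a hemisphere with $N$ has $\mu(E)=\frac12$ and $P(E)=\frac{2\pi}{4\pi}=\frac12$. This completes the proof of Theorem \ref{thm-main}.

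\section{Consequences}

We first prove Corollary \ref{cor-cheeger}.

(i) For $v\le\frac12$ we have $I_M(v)/v\ge2(1-v)\ge1$, so $h(M)\ge1$. Equality holds on $\mathbb P^1_1\times N$. Conversely, let $h(M)=1$, and choose sets $E_j$ with $0<\mu(E_j)\le\frac12$ and $P(E_j)/\mu(E_j)\to1$. By (\ref{eq-main}), $\mu(E_j)\to\frac12$, and so $P(E_j)\to\frac12$. Apply (\ref{eq-key}) with $\eta=\frac12$ and $t_0=0$, and let $j\to\infty$. We get $f_1=1$, and Proposition \ref{prop-rigid} gives the splitting.

(ii) Let $E_t=\{f>t\}$ and $v(t)=\mu(E_t)$. Then $f-\bar f=\int_{\mathbb R}(\mathbf 1_{E_t}-v(t))\,dt$. By (\ref{eq-main}) and the coarea formula,
$$
\int_M|f-\bar f|\,d\mu\le\int_{\mathbb R}2v(t)(1-v(t))\,dt\le\int_{\mathbb R}P(E_t)\,dt=\int_M|\nabla f|\,d\mu .
$$
To see that the constant is optimal, let $f$ approximate the indicator function of the product of a hemisphere with $N$.

(iii) On a closed Riemannian manifold of real dimension $n$ with $\Ric\ge0$, the function $I_M^{n/(n-1)}$ is concave on $[0,1]$ (see \cite{Ba}). We take $n=2m$ and use $I_M(0)=0$ and $I_M(\frac12)\ge\frac12$. This gives (iii). Equality holds at $v=\frac12$ on $\mathbb P^1_1\times N$.

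\medskip

Next we prove Corollary \ref{cor-min}. We may assume that $\Sigma$ is connected. Since $M$ is simply connected, $\Sigma$ bounds a domain. Let $\rho_0$ be the signed distance to $\Sigma$. Because $\Sigma$ is minimal and $\Ric\ge0$, the Jacobian of the normal exponential map is at most $1$ up to the cut locus, by the Heintze--Karcher comparison \cite{HK}. So $(\rho_0)_*\mu$ has a density which is everywhere at most $p=\Area(\Sigma)/\Vol(M)$.

Choose $c$ with $\mu\{\rho_0>c\}=\frac12$. Lemma \ref{lem-limit}, applied to $\rho=\rho_0-c$ with $\eta=\frac12$ and $t_0=0$, gives $1\le f_1\le2p$. If $p=\frac12$, then $f_1=1$, and Proposition \ref{prop-rigid} applies.

\section{Examples and a conjecture}

$\bullet$ {\it The projective space is not extremal at half volume.}

Let $m\ge2$, and give $\mathbb P^m$ the Fubini--Study metric with $\Ric=g$. It does not split, so Proposition \ref{prop-rigid} gives $f_1>1$ for $\eta=\frac12$ and $t_0=0$. By (\ref{eq-key}),
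$$
I_{\mathbb P^m}(\tfrac12)\ge\tfrac12f_1>\tfrac12=I_{\mathbb P^1\times\mathbb P^{m-1}}(\tfrac12),
$$
where the product also carries its Einstein metric with $\Ric=g$. So the inequality $I_M\ge I_{\mathbb P^m}$, which is the obvious candidate for a K\"ahler L\'evy--Gromov theorem, is false.

$\bullet$ {\it There is no single model space.}

Suppose that $m\ge2$, and that some K\"ahler manifold $M_0^m$ with $\Ric\ge g$ satisfies $I_{M_0}\le I_M$ for all such $M^m$. Then $I_{M_0}(\frac12)=\frac12$, so $M_0$ splits off $\mathbb P^1_1$. On the other hand, as $v\to0$,
$$I_M(v)\sim c(m)\Vol(M)^{-\frac1{2m}}\,v^{1-\frac1{2m}}$$
with $c(m)$ depending only on $m$ (see \cite{Ri}). Hence $\Vol(M_0)\ge\Vol(\mathbb P^m)$. By the equality case of the volume theorem in \cite{Zh}, $M_0$ is biholomorphic to $\mathbb P^m$. This is a contradiction.

\medskip

Thus the extremal manifold must change with $v$. A formal computation with the Calabi ansatz, in which the Duistermaat--Heckman density is the $(m-1)$-th power of an affine function, suggests the following answer.

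\begin{conjecture}
Let $(M^m,g)$ be a compact K\"ahler manifold with $\Ric\ge g$. Then for $0<v<1$,
$$
I_M(v)^2\ \ge\ 2\min_{-\frac1{1-v}\le\kappa\le\frac1v}\ \int_0^1\frac{\min\{t,v\}\,\big(1-\max\{t,v\}\big)}{\big(1+\kappa(t-v)\big)^{\frac{m-1}m}}\,dt .
$$
\end{conjecture}

The value $\kappa=0$ corresponds to $\mathbb P^1\times N$, and the value $\kappa=1/v$ corresponds to the geodesic balls of $\mathbb P^m$. At $v=\frac12$ the integral is an even convex function of $\kappa$, so the right hand side equals $\frac14$. Theorem \ref{thm-main} proves the conjecture at this value of $v$. The other values remain open for $m\ge2$.

\begin{thebibliography}{99}

\bibitem{AP} H. W. Alt and D. Phillips, \textit{A free boundary problem for semilinear elliptic equations.} J. Reine Angew. Math. \textbf{368} (1986), 63--107.

\bibitem{BL} D. Bakry and M. Ledoux, \textit{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator.} Invent. Math. \textbf{123} (1996), 259--281.

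\bibitem{BM} F. Baudoin and O. Munteanu, \textit{Improved Beckner--Sobolev inequalities on K\"ahler manifolds.} arXiv:1905.06781.

\bibitem{Ba} V. Bayle, \textit{A differential inequality for the isoperimetric profile.} Int. Math. Res. Not. (2004), no. 7, 311--342.

\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \textit{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations.} Invent. Math. \textbf{106} (1991), 489--539.

\bibitem{Bo} S. G. Bobkov, \textit{An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space.} Ann. Probab. \textbf{25} (1997), 206--214.

\bibitem{DS} V. Datar and H. Seshadri, \textit{Volume comparison and rigidity for positive holomorphic sectional curvature.} arXiv:2608.15850.

\bibitem{DM} N. De Ponti and A. Mondino, \textit{Sharp Cheeger--Buser type inequalities in $\mathrm{RCD}(K,\infty)$ spaces.} J. Geom. Anal. \textbf{31} (2021), 2416--2438.

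\bibitem{Fuj} K. Fujita, \textit{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds.} Amer. J. Math. \textbf{140} (2018), 391--414.

\bibitem{GS} B. Gidas and J. Spruck, \textit{Global and local behavior of positive solutions of nonlinear elliptic equations.} Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{Gr} M. Gromov, \textit{Paul L\'evy's isoperimetric inequality.} Appendix C in Metric structures for Riemannian and non-Riemannian spaces, Birkh\"auser, Boston, 1999.

\bibitem{HK} E. Heintze and H. Karcher, \textit{A general comparison theorem with applications to volume estimates for submanifolds.} Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 451--470.

\bibitem{Ko} S. Kobayashi, \textit{On compact K\"ahler manifolds with positive definite Ricci tensor.} Ann. of Math. \textbf{74} (1961), 570--574.

\bibitem{LMZ} C. Li, M. Miao and K. Zhang, \textit{The sharp volume gap for K\"ahler manifolds with positive Ricci curvature.} arXiv:2608.08193.

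\bibitem{LW} P. Li and J. Wang, \textit{Comparison theorem for K\"ahler manifolds and positivity of spectrum.} J. Differential Geom. \textbf{69} (2005), 43--74.

\bibitem{Lich} A. Lichnerowicz, \textit{G\'eom\'etrie des groupes de transformations.} Dunod, Paris, 1958.

\bibitem{Liu} G. Liu, \textit{K\"ahler manifolds with Ricci curvature lower bound.} Asian J. Math. \textbf{18} (2014), 69--99.

\bibitem{MM} L. Modica and S. Mortola, \textit{Un esempio di $\Gamma^-$-convergenza.} Boll. Un. Mat. Ital. B (5) \textbf{14} (1977), 285--299.

\bibitem{Mun} O. Munteanu, \textit{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds.} J. Differential Geom. \textbf{83} (2009), 163--187.

\bibitem{NZ} L. Ni and F. Zheng, \textit{Comparison and vanishing theorems for K\"ahler manifolds.} Calc. Var. Partial Differential Equations \textbf{57} (2018), Art. 151.

\bibitem{Ob} M. Obata, \textit{Certain conditions for a Riemannian manifold to be isometric with a sphere.} J. Math. Soc. Japan \textbf{14} (1962), 333--340.

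\bibitem{Ri} M. Ritor\'e, \textit{Isoperimetric inequalities in Riemannian manifolds.} Progress in Mathematics \textbf{348}, Birkh\"auser, Cham, 2023.

\bibitem{Zh} K. Zhang, \textit{On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature} (with an appendix by Y. Liu). Int. Math. Res. Not. (2022), no. 8, 6135--6156.

\end{thebibliography}
\end{document}
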